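# Subexponential distributions are not certifiable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diakonikolas, Hopkins, Pensia and Tiegel proved that the moment bounds of every subgaussian distribution have sum-of-squares (SoS) proofs, and asked whether the same holds for subexponential distributions. We show unconditionally that it does not. There are isotropic subexponential distributions on $\mathbb R^d$, with all marginals nearly Gaussian, whose fourth moment cannot be certified below $(\log d)^c$, even after half of the data is changed. Under the Exponential Time Hypothesis the obstruction applies to every polynomial-time algorithm: none can distinguish such a distribution from one having a marginal close to any prescribed law of mean 0 and variance 1. Consequently, the $O(\sqrt\varepsilon)$ resilience bound given by the covariance matrix is the best that can be efficiently certified for subexponential data.

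## 1. Introduction

Write $|\cdot|$ for the Euclidean norm and $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$. The letters $c,C$ denote positive absolute constants unless stated otherwise. A random vector is *isotropic* if it has mean 0 and covariance $I$.

The *resilience* of a distribution $Q$ with mean $\mu_Q$ is the largest shift of the mean caused by deleting an $\varepsilon$ fraction of its mass [SCV]:
$$\operatorname{res}_\varepsilon(Q)=\sup\{|\mu_{Q'}-\mu_Q| : Q'\le Q/(1-\varepsilon)\}.$$
For $X\sim Q$, $\varepsilon\le1/2$ and $t\ge2$, Hölder's inequality gives
$$\operatorname{res}_\varepsilon(Q)\le 2\varepsilon^{1-1/t}\sup_{|v|=1}\|\langle v,X-\mu_Q\rangle\|_t. \tag{1}$$

Zhu, Jiao and Steinhardt [ZJS] showed that Orlicz-norm bounds on one-dimensional marginals imply resilience and its analogues for covariance estimation and regression. Projecting the data onto the resulting class gives a robust estimator. For the mean of a subexponential distribution, it attains the optimal error $O(\varepsilon\log(1/\varepsilon))$.

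To compute such a projection, one must recognize members of the class. The case $t=2$ of (1) is an eigenvalue computation and gives $O(\sqrt\varepsilon)$. Efficient estimators that do better with unknown covariance use SoS certificates for higher moments [HL18, KSS, BP]. This raises the question of which tail assumptions can be certified.

### Previous results

Dimension-free SoS certificates exist for Poincaré distributions [KSS], for all subgaussian distributions [DHPT], and for all isotropic log-concave distributions [Sto]. The subexponential case was posed in [DHPT], and [Sto] settles its log-concave subcase. A bounded fourth moment can always be certified with a loss of $\sqrt d$ [HT].

If only the fourth moment is assumed bounded, certification is hard under the Exponential Time Hypothesis [BBH+], and SoS lower bounds are known [HNW, HT]. If a fixed number of moments are assumed subgaussian, hardness was known under the Small-Set Expansion Hypothesis [BBH+, HL19]. Hardness of certifying resilience $o(\sqrt\varepsilon)$ was known under the same hypothesis [HL19]. None of these lower bounds applies to subexponential distributions.

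### New results

Call an isotropic $X$ **$\eta$-near-Gaussian** if, for every unit $v$, the marginal $\langle v,X\rangle$ can be coupled with a standard Gaussian $g$ so that
$$\|\langle v,X\rangle-g\|_p\le\eta p\qquad\text{for all }p\ge2.$$
Then $\|\langle v,X\rangle\|_p\le\sqrt p+\eta p$. For $\eta\le1$, such an $X$ is subexponential with an absolute constant, and its moments are subgaussian up to order $\eta^{-2}$.

For even $D\ge4$, let $\operatorname{sos}_D(Q)$ be the infimum of all $B$ for which there is a polynomial identity
$$B-\mathbb E_Q\langle v,X-\mu_Q\rangle^4=\sum_j h_j(v)^2+h(v)(|v|^2-1)$$
with $\deg h_j\le D/2$ and $\deg h\le D-2$. Set it to $\infty$ if $Q$ has no fourth moment. If $B|v|^4-\mathbb E_Q\langle v,X-\mu_Q\rangle^4$ is a sum of squares, as required in [DHPT], then $\operatorname{sos}_4(Q)\le B$.

**Theorem 1.** Let $D\ge4$ be even, let $r\ge1$ be an integer, and let $0<\eta\le1/2$. If
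$$\log d\ge (CD^2)^r\log(1/\eta),$$
there is an $\eta$-near-Gaussian distribution $P$ on $\mathbb R^d$ such that
$$\operatorname{sos}_D(Q)\ge2^{r-8}\quad\text{for every }Q\text{ with }\mathrm{TV}(P,Q)\le1/2.$$
With probability at least $0.98$, the same bound holds for every $Q$ within total variation distance $1/2$ of the empirical distribution of $n\ge1000$ samples from $P$.

This answers the question of [DHPT] negatively. For all large $d$ it gives the following.

- Some subexponential distribution has $\operatorname{sos}_4\ge(\log d)^c$.
- Certifying any fixed bound $K$ for all subexponential distributions requires degree $(\log d)^{c_K}$, with $c_K>0$.
- Subgaussian moments up to order $d^{c_K}$, together with subexponential tails, do not imply $\operatorname{sos}_4\le K$.

The next theorem covers all algorithms. By ETH we mean the Exponential Time Hypothesis for randomized algorithms. An algorithm may read a sample coordinate to accuracy $2^{-b}$ at cost $b$. We write $W_2$ for the quadratic Wasserstein distance.

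**Theorem 2.** Assume ETH. Fix a law $\nu$ on $\mathbb R$ with mean 0 and variance 1, an integer $k\ge1$, and $\eta>0$. There is $c=c(\nu,k,\eta)>0$ such that no algorithm running in time $d^{(\log d)^c}$, given samples of an isotropic $X\in\mathbb R^d$, distinguishes the following cases with probability $2/3$.

- **(A)** $X$ is $\eta$-near-Gaussian.
- **(B)** There are orthonormal $v_1,\dots,v_k$ such that the marginals $\langle v_j,X\rangle$ are independent, and each has law within $W_2$ distance $\eta$ of $\nu$.

Identify a data set with its empirical distribution. Call it *$\varepsilon$-fragile* if every distribution $Q$ with finite mean within total variation distance $1/2$ of it has $\operatorname{res}_\varepsilon(Q)\ge\sqrt\varepsilon/32$.

**Corollary 3.** Assume ETH. Fix $\varepsilon\in(0,1/2)$ and an even $p$. A bounded-error polynomial-time algorithm that rejects every $\varepsilon$-fragile data set can do neither of the following.

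1. Accept $n(d)$ samples from every isotropic distribution satisfying $\|\langle v,X\rangle\|_t\le t$ for all unit $v$ and all $t\ge2$. Here $n(d)\ge d$ is any fixed polynomial.
2. Accept every data set that has $\operatorname{res}_\varepsilon\le C\varepsilon\sqrt{\log(1/\varepsilon)}$ and whose centered marginals have $L_t$ norm at most $2\sqrt t$ for all even $t\le p$.

Part 1 says that the covariance certificate is optimal for subexponential data, up to a constant factor. Part 2 bases the certification barriers of [HL19] on ETH in place of the Small-Set Expansion Hypothesis. It also shows that the total variation distance to a resilient class, which the projection in [ZJS] minimizes, is hard to approximate: distance $0$ cannot be distinguished from distance at least $1/2$.

**Scope.** These are lower bounds for certification. They do not rule out an estimator that relies on the distributional assumption without verifying it. Such mean estimators exist when the covariance is known [ZJS, Theorem 3.5; DKP]. For unknown covariance, that question from [HL19] remains open.

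### Idea of the proof

Up to added Gaussian noise, the marginals of our distribution are multilinear forms in $r$ independent random vectors. The construction encodes a constraint system. A satisfying assignment gives a marginal that factors into $r$ nearly Gaussian variables, with fourth moment about $3^r$. If the system is far from satisfiable, no marginal comes close to factoring.

Forms that are far from factoring are approximately Gaussian, as in the fourth moment theorem [NP]. Their high moments, however, may still grow like $p^{r/2}$. The new step is to give the $r$ vectors widely separated dimensions. For a given $p$, the low-dimensional vectors are controlled by boundedness and the high-dimensional ones by concentration. The moments then grow only like $p$, with a constant independent of $r$.

The encoding in Section 4 uses the uniformity test of Chen and Drucker [CD], analyzed for entangled states by Natarajan and Zhang [NZ], and birthday repetition [AIM, MR]. We prove the versions we need, using a replication argument akin to that of [Man]. The link between such tests and fourth moments comes from [HM, BBH+]. Its use for SoS lower bounds comes from [HNW].

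## 2. Results we use

A *spherical vector* in an $n$-dimensional Euclidean space is a uniform point $G$ on the sphere of radius $\sqrt n$. It is isotropic in that space, and for $t$ in the space,
$$\mathbb E\langle t,G\rangle^4=\frac{3n}{n+2}|t|^4. \tag{2}$$

**Fact A** ([Ver, Theorems 5.1.4, 3.1.1 and 2.8.2]). Let $n,p\ge2$.

1. If $h\ge0$ is $\Lambda$-Lipschitz, then $\big\|h(G)-\|h(G)\|_2\big\|_p\le C\Lambda\sqrt{\min(p,n)}$.
2. If $R\ge0$ and $nR^2\sim\chi^2_n$, then $\|R-1\|_p\le C\sqrt{p/n}$.
3. Let $e_j$ be independent and centered, with $\|e_j\|_t\le\eta t$ for all $t\ge2$. If $\sum a_j^2\le1$, then $\|\sum a_je_j\|_p\le C\eta p$.

Item 1 is usually stated with the mean as center and with $\sqrt p$ on the right. Our form follows because $\|h\|_2-\mathbb Eh\le\sqrt{\operatorname{Var}h}$, and because $h$ varies by at most $2\Lambda\sqrt n$.

A *pseudo-expectation of degree $D$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}h^2\ge0$ whenever $\deg h\le D/2$. It *satisfies* an equation $a=0$ if $\tilde{\mathbb E}[ha]=0$ whenever $\deg(ha)\le D$.

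A system of $m$ constraints is *$\kappa$-unsatisfiable* if every assignment violates at least $\kappa m$ of them.

**Fact B** ([Gri, Sch]). There is $\gamma\in(0,1)$ with the following property. For every large $m$, there is a $\frac14$-unsatisfiable system of $m$ equations $z_iz_jz_k=\pm1$, each on three distinct $\pm1$ variables, and a pseudo-expectation of degree $\gamma m$ satisfying these equations and all $z_i^2=1$.

**Fact C** ([Din]). There are $\kappa>0$ and a polynomial-time map from 3-CNF formulas of size $n$ to formulas with $m\le n\operatorname{polylog}n$ clauses, each on three distinct variables. It maps satisfiable formulas to satisfiable ones, and unsatisfiable formulas to $\kappa$-unsatisfiable ones.

By Fact C and the sparsification lemma [IPZ], ETH rules out distinguishing these two cases in time $\exp(O(m^{1-\alpha}))$ for any fixed $\alpha>0$.

## 3. Multilinear forms at separated scales

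Let $V_i\subseteq H_i$, for $i\in[r]$, be Euclidean spaces with $n_i=\dim V_i\ge2$. Put
$$N_0=1,\qquad N_j=\prod_{i\le j}(1+n_i).$$
Let $G_i$ be independent spherical vectors in $V_i$. For $S\subseteq[r]$, write $V_S$, $H_S$ and $G_S$ for the tensor products over $i\in S$.

**Proposition 4.** Let $\mathcal S$ be a family of nonempty subsets of $[r]$. For each $S\in\mathcal S$, let $M_S$ be an orthogonal projection on $H_S$. Suppose that whenever $j\in S$ and $j<\max S$,
$$|M_S(w\otimes y)|^2\le\delta_j\quad\text{for all unit }w\in V_j,\ y\in V_{S\setminus\{j\}}. \tag{3}$$
Then $Y=(M_SG_S)_{S\in\mathcal S}$ is centered and $\operatorname{Cov}Y\preceq I$. If $Z\sim N(0,I-\operatorname{Cov}Y)$ is independent of the $G_i$, then $X=Y+Z$ is $\eta$-near-Gaussian with
$$\eta=Cr\Big(\sum_{j<r}\sqrt{N_{j-1}\delta_j}+\max_i n_i^{-1/2}\Big). \tag{4}$$

In (4), $\delta_j$ is multiplied only by the dimensions of the *earlier* spaces. This is what makes separated scales useful.

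*Proof.* Fix a unit vector $v=(v_S)$, and let $f_S$ be the orthogonal projection of $M_Sv_S$ onto $V_S$. Then
$$\langle v,Y\rangle=\sum_S\langle f_S,G_S\rangle.$$
The terms are centered and uncorrelated, so the variance is $\sum|f_S|^2\le1$. This proves the first assertion, and shows that $X$ is isotropic.

For $w\in V_j$, let $\partial_wf_S$ be the contraction of $f_S$ with $w$ in position $j$. If $j\in S$ and $j<\max S$, then (3) gives
$$|\partial_wf_S|=\sup_{y\in V_{S\setminus\{j\}},\,|y|=1}\langle v_S,M_S(w\otimes y)\rangle\le\sqrt{\delta_j}\,|w|\,|v_S|. \tag{5}$$

Group the terms according to $\max S$:
$$\langle v,Y\rangle=\sum_{i=1}^r\langle F_i,G_i\rangle.$$
Here $F_i\in V_i$ is a function of $G_1,\dots,G_{i-1}$ that is affine in each argument. Let $\sigma_i^2=\mathbb E|F_i|^2$, so that $\sum\sigma_i^2=\operatorname{Var}\langle v,Y\rangle$.

**Step 1: $|F_i|$ concentrates.** Fix $i$, and for $0\le j<i$ put
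$$A_j=\big(\mathbb E[\,|F_i|^2\mid G_1,\dots,G_j]\big)^{1/2}.$$
Thus $A_0=\sigma_i$ and $A_{i-1}=|F_i|$.

Fix $j\ge1$ and the values of $G_1,\dots,G_{j-1}$. Then $A_j$ is the norm of an affine function of $G_j$ with values in the Hilbert space $\mathcal H=L_2(G_{j+1},\dots,G_{i-1};V_i)$. Write the linear part of this function, evaluated at $w\in V_j$, as
$$\sum_\phi\phi(G_1,\dots,G_{j-1})\,B_\phi(w),\qquad B_\phi(w)\in\mathcal H.$$
Here $\phi$ ranges over the monomials, in orthonormal coordinates, of degree at most one in each of $G_1,\dots,G_{j-1}$.

These monomials are orthonormal in $L_2$. Hence, by (5),
$$\sum_\phi\|B_\phi(w)\|_{\mathcal H}^2=\sum_{S\ni j,\ \max S=i}|\partial_wf_S|^2\le\delta_j|w|^2.$$
They also satisfy $\sum_\phi\phi^2=\prod_{l<j}(1+|G_l|^2)=N_{j-1}$ at every point. By Cauchy–Schwarz, $A_j$ is therefore $\sqrt{N_{j-1}\delta_j}$-Lipschitz in $G_j$.

The $L_2$ norm of $A_j$ over $G_j$ is $A_{j-1}$. Apply Fact A(1) conditionally and sum over $j$:
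$$\big\||F_i|-\sigma_i\big\|_p\le C\sum_{j<i}\sqrt{\min(p,n_j)\,N_{j-1}\delta_j}. \tag{6}$$

**Step 2: the coupling.** Let $\zeta_i=\langle F_i/|F_i|,G_i\rangle$, using a fixed unit vector when $F_i=0$. By rotation invariance, $\zeta_i$ is independent of $G_1,\dots,G_{i-1}$ and has the law of one coordinate of $G_i$. In particular, the $\zeta_i$ are independent.

Take $R_i\ge0$ with $n_iR_i^2\sim\chi^2_{n_i}$, independent of each other and of everything else. Then the $g_i=R_i\zeta_i$ are independent standard Gaussians. Since $\|R_i\|_p\ge1$, we have $\|\zeta_i\|_p\le\|g_i\|_p\le\sqrt p$.

The variable $g=\sum\sigma_ig_i+\langle v,Z\rangle$ is a standard Gaussian, and
$$\langle v,X\rangle-g=\sum_i(|F_i|-\sigma_i)\zeta_i+\sum_i\sigma_i(1-R_i)\zeta_i.$$
The two random factors in each summand are independent. So (6) and Fact A(2) bound the $L_p$ norm of the right side by $\eta p$. ∎

## 4. Encoding a constraint system

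Consider $m$ constraints on Boolean variables, each with exactly $q\ge2$ satisfying assignments to its own variables. We will use $q=4$ for parity equations and $q=7$ for clauses.

A *label* $(a,b)\in\Omega=[m]\times[q]$ denotes the $b$-th satisfying assignment of constraint $a$. We call $a$ its *address*. Two labels are *compatible* if they agree on all shared variables. For tuples $\alpha\in\Omega^s$ and $\beta\in\Omega^\ell$, write $\alpha\sim\beta$ if every entry of $\alpha$ is compatible with every entry of $\beta$.

On $\mathbb R^\Omega$, let $T_0$ be the orthogonal projection onto the constant vectors. Let $T_1$ be the orthogonal projection onto the vectors $x$ with $\sum_bx_{a,b}=0$ for every $a$. Their ranges are orthogonal, so
$$\Pi_s=\sum_{\substack{\tau\in\{0,1\}^s\\ \tau\text{ has at least }s/(2q)\text{ zeros}}}T_{\tau_1}\otimes\cdots\otimes T_{\tau_s}$$
is an orthogonal projection. It commutes with permutations of the factors. Let $U_s$ be its range.

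For $s\le m$, the symmetric tensors in $U_s$ satisfy
$$\dim\big(U_s\cap\operatorname{Sym}^s(\mathbb R^\Omega)\big)\ge\binom{(q-1)m}{\lfloor s/2\rfloor}\ge2^{\lfloor s/2\rfloor}. \tag{7}$$
To see this, symmetrize products of $\lceil s/2\rceil$ copies of the constant vector and $\lfloor s/2\rfloor$ distinct vectors from an orthonormal basis of the range of $T_1$.

### Unsatisfiable systems

For a unit vector $w\in U_s$, *sampling from $w$* means choosing $\alpha\in\Omega^s$ with probability $w(\alpha)^2$.

**Lemma 5.** For $A\subseteq[m]$, a tuple sampled from a unit $w\in U_s$ has no address in $A$ with probability at most $\exp(-s|A|/(2qm))$.

*Proof.* Decompose $w=\sum_\tau w_\tau$ according to the definition of $\Pi_s$. Fix a list of addresses $\mathbf a\in[m]^s$. The vector $w_\tau(\mathbf a,\cdot)\in(\mathbb R^q)^{\otimes s}$ is constant in $b_j$ if $\tau_j=0$, and sums to zero over $b_j$ if $\tau_j=1$. These vectors are therefore orthogonal for different $\tau$, and the probability of $\mathbf a$ is $\sum_\tau|w_\tau(\mathbf a,\cdot)|^2$.

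The $\tau$-th term does not depend on $a_j$ when $\tau_j=0$. Its sum over the lists avoiding $A$ is thus at most $(1-|A|/m)^{s/(2q)}|w_\tau|^2$. Now sum over $\tau$. ∎

**Lemma 6.** Suppose the system is $\kappa$-unsatisfiable and $1\le s,\ell\le m$. Let $M$ be the projection onto the coordinates $(\alpha,\beta)\in\Omega^s\times\Omega^\ell$ with $\alpha\sim\beta$. For every Euclidean space $H$ and all unit $w\in U_s$ and $y\in U_\ell\otimes H$,
$$|(M\otimes I_H)(w\otimes y)|^2\le2\exp\Big(-\frac{\kappa^2s\ell}{36q^2m}\Big).$$

*Proof.* Expanding $y$ in an orthonormal basis of $H$ reduces the claim to $y\in U_\ell$. The left side is then $\delta=\Pr[\alpha\sim\beta]$, where $\alpha$ and $\beta$ are sampled independently from $w$ and $y$.

Put $t=\lceil8qm/(\kappa\ell)\rceil\le9qm/(\kappa\ell)$, and sample $\beta_1,\dots,\beta_t$ independently from $y$. By Jensen's inequality,
$$\delta^t\le\Pr[\alpha\sim\beta_j\text{ for all }j].$$

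Call a constraint *covered* if it is an address of some $\beta_j$. Call it *blocked* if none of its labels is compatible with all entries of all the $\beta_j$.

For each covered, unblocked constraint, choose a label compatible with all these entries. Distinct labels with the same address are incompatible, so the chosen label is itself one of the entries. The chosen labels are therefore pairwise compatible, and a single assignment satisfies all covered, unblocked constraints. Hence at least $\kappa m/2$ constraints are uncovered, or at least $\kappa m/2$ are blocked.

By Lemma 5 and a union bound over subsets of $[m]$, the first event has probability at most $2^me^{-t\kappa\ell/(4q)}\le e^{-m}$. In the second event, $\alpha$ must avoid all blocked addresses. By Lemma 5, this has conditional probability at most $e^{-\kappa s/(4q)}$.

So $\delta^t\le2e^{-\kappa s/(4q)}$. Taking $t$-th roots finishes the proof. ∎

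### Satisfiable and pseudo-satisfiable systems

Consider these quadratic equations in $u\in\mathbb R^\Omega$:
$$u_\omega u_{\omega'}=0\ \ (\omega,\omega'\text{ incompatible}),\qquad|u|^2=1,\qquad|T_0u|^2=\tfrac1q,\qquad|T_1u|^2=1-\tfrac1q. \tag{8}$$
They imply, with no increase in degree,
$$|\Pi_su^{\otimes s}|^2=\sum_\tau\prod_{j=1}^s|T_{\tau_j}u|^2=\theta_s, \tag{9}$$
where
$$\theta_s:=\Pr\big[\operatorname{Bin}(s,1/q)\ge s/(2q)\big]\ge1-e^{-s/(8q)}.$$

**Lemma 7.** For a satisfiable system, (8) has a real solution. For the systems of Fact B, some pseudo-expectation in $u$ of degree $\gamma m/3$ satisfies (8).

*Proof.* Let $\chi_{a,b}(z)$ be the indicator that the assignment $z$ agrees with the label $(a,b)$, and put $u_{a,b}=\chi_{a,b}(z)/\sqrt m$. If $z$ satisfies the system, then
$$\chi_\omega\chi_{\omega'}=0\ \ (\omega,\omega'\text{ incompatible}),\qquad\chi_\omega^2=\chi_\omega,\qquad\sum_b\chi_{a,b}=1.$$
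These imply (8), because
$$|T_0u|^2=\frac1{qm}\Big(\sum_{a,b}u_{a,b}\Big)^2,\qquad|T_1u|^2=|u|^2-\frac1q\sum_a\Big(\sum_bu_{a,b}\Big)^2.$$

For parity equations, $\chi_{a,b}$ is a product of three factors $(1\pm z_i)/2$. The first two relations follow in degree 6 from $z_i^2=1$. The third is constraint $a$ itself, since $\sum_b\chi_{a,b}=(1\pm z_iz_jz_k)/2$. So each equation in (8) follows in degree 6 from the equations of Fact B. The functional $h\mapsto\tilde{\mathbb E}\,h(u(z))$ is then the required pseudo-expectation. ∎

## 5. Proof of Theorem 1

### Construction

Let $m$ and $L\ge2$ be integers chosen below. For each $i\in[r]$, take a system from Fact B with $m_i=L^{i-1}m$ equations and label set $\Omega_i$. Put
$$s_i=\Big\lfloor\frac{\gamma m_i}{6D}\Big\rfloor,\qquad H_i=\operatorname{Sym}^{s_i}(\mathbb R^{\Omega_i}),\qquad V_i=H_i\cap U_{s_i}.$$
Add one more pair of spaces:
$$H_{r+1}=\bigotimes_{i\le r}H_i,\qquad V_{r+1}=\bigotimes_{i\le r}V_i.$$

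The space $H_{[r+1]}$ contains two copies of each $H_i$ with $i\le r$. Let $M_i$ be the projection of Lemma 6 acting on these two copies. It preserves $H_i\otimes H_i$, because the relation $\alpha\sim\beta$ does not depend on the order of the entries. Let $M=\bigotimes_iM_i$.

Apply Proposition 4 to these $r+1$ spaces, with $\mathcal S=\{[r+1]\}$. We obtain
$$Y=M(G_1\otimes\cdots\otimes G_{r+1}),\qquad X=Y+Z\in\mathbb R^{d_0}.$$

### Tails

Our choice of $m$ will ensure $s_j\ge\gamma m_j/(12D)$. Since $|Mx|\le|M_jx|$ for every $x$, Lemma 6 gives (3) with
$$\delta_j=2\exp(-c_1m_j/D^2)$$
for an absolute constant $c_1\in(0,1)$.

Also $\dim H_i=\binom{4m_i+s_i-1}{s_i}\le2^{5m_i}$. Hence $1+n_i\le e^{4m_i}$ and $N_{j-1}\le e^{8m_j/L}$ for $i,j\le r$. Choose $L=\lceil16D^2/c_1\rceil$. Then
$$N_{j-1}\delta_j\le2\exp\big(-c_1m_j/(2D^2)\big). \tag{10}$$

By (4), (7) and (10), $X$ is $\eta_0$-near-Gaussian with $\eta_0\le Cr^2e^{-cm/D^2}$. Choose
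$$m=\lceil C'D^2\log(r/\eta)\rceil$$
with $C'$ a large absolute constant. Then $\eta_0$ is at most $\eta$ divided by the constant in Fact A(3). Moreover, all $n_i\ge100$ and all $\theta_{s_i}\ge0.99$. Finally,
$$\log d_0\le16L^{r-1}m\le(CD^2)^r\log(1/\eta). \tag{11}$$

### A pseudo-direction with large fourth moment

For each $i\le r$, Lemma 7 gives a pseudo-expectation in variables $u_i\in\mathbb R^{\Omega_i}$, of degree $\gamma m_i/3\ge2s_iD$. Let $\tilde{\mathbb E}$ be their tensor product. A tensor product of positive semidefinite moment matrices is positive semidefinite. So $\tilde{\mathbb E}h^2\ge0$ whenever $h$ has degree at most $s_iD$ in each $u_i$.

Define
$$v(u)=\Big(\bigotimes_{i\le r}u_i^{\otimes s_i}\Big)^{\otimes2}\in H_{[r+1]},\qquad\mathcal Lh=\tilde{\mathbb E}\,h(v(u)).$$
The vector $v(u)$ has degree $2s_i$ in $u_i$. Thus $\mathcal L$ is a pseudo-expectation in $v$ of degree $D$. By (8), it satisfies $|v|^2=1$.

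Every coordinate of $v(u)$ that $M$ removes is a monomial divisible by the product of two incompatible labels' variables. We may therefore replace $Mv(u)$ by $v(u)$ under $\tilde{\mathbb E}$.

After this replacement, $\langle v(u),Y\rangle$ becomes a product of $r+1$ independent linear forms. The projection of $u_i^{\otimes s_i}$ onto $V_i$ is $\Pi_{s_i}u_i^{\otimes s_i}$. So (2) and (9) give
$$\mathcal L\,\mathbb E\langle v,Y\rangle^4=\prod_{i\le r+1}\frac{3n_i}{n_i+2}\ \prod_{i\le r}\theta_{s_i}^4\ \ge\ 2^r.$$

Put $\varphi(x)=\mathcal L\langle v,x\rangle^4$. If $W$ is centered and independent of $Y$, then
$$\mathbb E\langle v,Y+W\rangle^4-\mathbb E\langle v,Y\rangle^4=6\,\mathbb E\big[\langle v,Y\rangle^2\langle v,W\rangle^2\big]+\mathbb E\langle v,W\rangle^4,$$
which is an average of squares. Consequently, if $X'$ is an independent copy of $X$,
$$\mathbb E\varphi(X)\ge2^r,\qquad\mathbb E\varphi(X-X')\ge2^r. \tag{12}$$
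Applying $\mathcal L$ to any certificate now shows that the law of $X$ has $\operatorname{sos}_D\ge2^r$.

### Changing half of the distribution does not help

We have $0\le\varphi(x)\le|x|^4$, because $|x|^4|v|^4-\langle v,x\rangle^4$ is a sum of squares in $v$. The coordinates of $X$ have bounded eighth moments, so $\mathbb E\varphi(X-X')^2\le Cd_0^4$.

Let $P$ be the joint law of $k=\lceil C''d_0^4\rceil$ independent copies of $X$, padded to dimension $d$ with independent standard Gaussians. By (11), this is possible if the constant in the theorem is large enough. Coupling each block separately and using Fact A(3) shows that $P$ is $\eta$-near-Gaussian.

Let $\mathcal L'$ be the average, over $j\in[k]$, of the functional that applies $\mathcal L$ to block $j$ and sets all other variables to zero. It is a pseudo-expectation of degree $D$ satisfying $|v|^2=1$, and
$$\mathcal L'\langle v,x\rangle^4=\frac1k\sum_{j=1}^k\varphi(x^{(j)}).$$
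By (12) and Chebyshev's inequality, the event
$$\mathcal E=\{(x,x'):\mathcal L'\langle v,x-x'\rangle^4\ge2^{r-1}\}$$
has probability at least $0.999$ under $P\otimes P$, provided $C''$ is large.

Let $\hat P$ be the empirical distribution of $n\ge1000$ samples. The expected $\hat P\otimes\hat P$ mass of the complement of $\mathcal E$ is at most $0.001+1/n\le0.002$. By Markov's inequality, $(\hat P\otimes\hat P)(\mathcal E)\ge7/8$ with probability at least $0.98$.

Now let $P_*$ be any distribution with $(P_*\otimes P_*)(\mathcal E)\ge7/8$, and suppose $\mathrm{TV}(P_*,Q)\le1/2$. The measure $\min(P_*,Q)^{\otimes2}$ has mass at least $1/4$ and lies below both product measures. Hence $(Q\otimes Q)(\mathcal E)\ge1/8$.

Apply the identity
$$8a^4+8b^4=(a-b)^4+6(a^2-b^2)^2+(a+b)^4$$
with $a=\langle v,x-\mu_Q\rangle$ and $b=\langle v,x'-\mu_Q\rangle$. It gives
$$16\,\mathcal L'\,\mathbb E_Q\langle v,x-\mu_Q\rangle^4\ \ge\ \mathbb E_{Q\otimes Q}\,\mathcal L'\langle v,x-x'\rangle^4\ \ge\ 2^{r-4}.$$
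Thus $\operatorname{sos}_D(Q)\ge2^{r-8}$. ∎

**Remark.** At each fixed degree, certification fails even for tails strictly lighter than exponential. Put $\rho=c_1/(16D^2)$, and use $\min(p,n_j)\le p^{1-\rho}e^{4\rho m_j}$ in (6). With (10), this gives $\big\||F_{r+1}|\big\|_p\le Cp^{(1-\rho)/2}$. The vector $X$ above therefore satisfies $\|\langle v,X\rangle\|_p\le Cp^{1-\rho/2}$ for all unit $v$ and all $p\ge2$, uniformly in $r$.

## 6. Proof of Theorem 2

We first show that multilinear polynomials in Gaussians approximate any law.

**Lemma 8.** Let $\nu$ have mean 0 and variance 1, and let $\eta>0$. There are an integer $t$ and coefficients $(\lambda_S)_{\emptyset\ne S\subseteq[t]}$ with $\sum\lambda_S^2=1$ such that, for independent standard Gaussians $g_i$, the law of $\sum_S\lambda_S\prod_{i\in S}g_i$ is within $W_2$ distance $\eta/2$ of $\nu$.

*Proof.* Write $\nu$ as the law of $h(g)$ for a standard Gaussian $g$. Approximate $h$ in $L_2$ by a finite combination $\sum_{j=1}^Ja_jh_j$ of orthonormal Hermite polynomials, with $\sum a_j^2=1$. For $t\ge J$, take
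$$g=t^{-1/2}\sum_{i\le t}g_i,\qquad e_j=\binom tj^{-1/2}\sum_{|S|=j}\prod_{i\in S}g_i.$$
The $e_j$ are orthonormal. Gaussian integration by parts gives
$$\mathbb E[h_j(g)e_j]=\Big(j!\binom tj t^{-j}\Big)^{1/2}\longrightarrow1\qquad(t\to\infty).$$
So $\|e_j-h_j(g)\|_2\to0$, and $\sum a_je_j$ works for large $t$. ∎

Take $t$ and $(\lambda_S)$ from Lemma 8, and put $r=kt$. These are constants. We are given a formula with $m$ clauses that is either satisfiable or $\kappa$-unsatisfiable, as in Fact C. We may assume that $m$ is large.

**Construction.** Use Section 4 with $q=7$. For $i\in[r]$, put
$$s_i=\lfloor m^{1-3^{-i}}\rfloor,\qquad H_i=(\mathbb R^\Omega)^{\otimes s_i},\qquad V_i=U_{s_i}.$$
Let $\mathcal S$ consist of all nonempty subsets of $[r]$. Let $M_S$ keep the coordinate $(\alpha_i)_{i\in S}$ exactly when $\alpha_i\sim\alpha_j$ for all distinct $i,j\in S$.

Define $X=Y+Z$ as in Proposition 4. The bound $\operatorname{Cov}Y\preceq I$ did not use (3), so $X$ is well defined and isotropic for every formula.

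**An unsatisfiable formula gives (A).** Apply Lemma 6 to the positions $j$ and $\max S$. It gives (3) with $\delta_j=2\exp(-c_2s_j^2/m)$, for a constant $c_2>0$. We have
$$\log N_{j-1}=O\big(m^{1-3\cdot3^{-j}}\log m\big),\qquad s_j^2/m\sim m^{1-2\cdot3^{-j}}.$$
Thus $N_{j-1}\delta_j\to0$ as $m\to\infty$. Also $n_i\to\infty$, by (7). Proposition 4 gives (A) for large $m$.

**A satisfiable formula gives (B).** Let $u$ solve (8). Define a unit vector $v_1$ by its blocks:
$$(v_1)_S=\lambda_S\bigotimes_{i\in S}u^{\otimes s_i}\quad\text{for }\emptyset\ne S\subseteq[t],$$
with all other blocks zero. By (8), each block is fixed by $M_S$. By (9),
$$\langle v_1,Y\rangle=\sum_S\lambda_S\prod_{i\in S}\langle u^{\otimes s_i},G_i\rangle=\sum_S\lambda_S\prod_{i\in S}\sqrt{\theta_{s_i}}\,\zeta_i,$$
where the $\zeta_i$ are independent and $\zeta_i$ has the law of one coordinate of $G_i$.

Couple $g_i=R_i\zeta_i$ as in Section 3. Then $\|\sqrt{\theta_{s_i}}\zeta_i-g_i\|_2\to0$ as $m\to\infty$. By independence, the $L_2$ distance between $\langle v_1,Y\rangle$ and the polynomial of Lemma 8 tends to zero. Also
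$$\operatorname{Var}\langle v_1,Z\rangle=1-\operatorname{Var}\langle v_1,Y\rangle\to0.$$
So for large $m$, the law of $\langle v_1,X\rangle$ is within $W_2$ distance $\eta$ of $\nu$.

Define $v_j$ in the same way on the indices $(j-1)t+1,\dots,jt$. The vectors $v_j$ occupy disjoint blocks and involve disjoint sets of the $G_i$. The blocks of $Z$ are independent, since $\operatorname{Cov}Y$ is block diagonal. The $v_j$ are therefore orthonormal, and their marginals are independent. This is (B).

**Running time.** Put $c=3^{-r}$. The dimension of $X$ satisfies $\log d=O(m^{1-c}\log m)$. The matrices $M_S$ and $\Pi_S=\bigotimes_{i\in S}\Pi_{s_i}$ are rational and computable in time $\operatorname{poly}(d)$.

Using fresh standard Gaussian vectors $\xi,\xi',\xi''$ each time, we can generate
$$G_i=\sqrt{n_i}\,\frac{\Pi_{s_i}\xi}{|\Pi_{s_i}\xi|},\qquad Z_S=M_S(I-\Pi_S)\xi'+(I-M_S)\xi''.$$
Indeed, this $Z_S$ has covariance $I-M_S\Pi_SM_S$. A sample of $X$ can thus be produced to accuracy $2^{-b}$ in expected time $\operatorname{poly}(d,b)$.

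A distinguisher running in time $d^{(\log d)^c}$ would therefore decide the formula in time
$$\exp\big(O((\log d)^{1+c})\big)\le\exp\big(m^{1-c^2}\operatorname{polylog}m\big).$$
This contradicts ETH. ∎

## 7. Proof of Corollary 3

Increasing $p$ only strengthens the claim, so assume $p\ge2\lceil\log(1/\varepsilon)\rceil$. Let $R=\varepsilon^{-1/2}$. Let $\nu$ put mass $\varepsilon/2$ on each of $\pm R$, and the remaining mass on 0.

Apply Theorem 2 with $\eta=1/(10\sqrt p)$ and $k=\lceil C/\varepsilon\rceil$. Let $\hat P$ be the empirical distribution of $n\ge d$ samples of $X$.

**In case (B), $\hat P$ is $\varepsilon$-fragile with probability $1-o(1)$.** By the $W_2$ bound and Markov's inequality, for each $j$ and each sign,
$$\Pr[\pm\langle v_j,X\rangle\ge R/2]\ge\varepsilon/2-4\eta^2\varepsilon\ge\varepsilon/3.$$

For $\tau\in\{\pm1\}^k$, let $E_\tau$ be the set of points $x$ such that $\tau_j\langle v_j,x\rangle\ge R/2$ for at least $\varepsilon k/4$ indices $j$. Independence and Chebyshev's inequality give $\Pr[X\in E_\tau]\ge0.9$. Since $k$ is constant, with probability $1-o(1)$ we have $\hat P(E_\tau)\ge3/4$ for every $\tau$.

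Suppose $\mathrm{TV}(\hat P,Q)\le1/2$. Choose $\tau$ so that $\tau_j\langle v_j,\mu_Q\rangle\le0$ for all $j$. Then $Q(E_\tau)\ge1/4$, so for some $j$,
$$Q\{x:\tau_j\langle v_j,x-\mu_Q\rangle\ge R/2\}\ge\varepsilon/16.$$
Deleting mass $\varepsilon/16$ from this set moves the mean by at least $\varepsilon R/32=\sqrt\varepsilon/32$.

**In case (A), the algorithm must accept.** We have $\|\langle v,X\rangle\|_t\le\sqrt t+\eta t\le t$ for all $t\ge2$. So the distribution is one of those in part 1.

For part 2, take $n$ to be a sufficiently large polynomial in $d$. By Chebyshev's inequality, with probability $1-o(1)$ all empirical moment tensors of order at most $p$ are within $0.01$ of their expectations in Frobenius norm.

Since $\|\langle v,X\rangle\|_t\le1.1\sqrt t$ for $2\le t\le p$, the centered marginals of $\hat P$ then have $L_t$ norm at most $2\sqrt t$ for all even $t\le p$. Inequality (1) with $t=2\lceil\log(1/\varepsilon)\rceil$ gives $\operatorname{res}_\varepsilon(\hat P)\le C\varepsilon\sqrt{\log(1/\varepsilon)}$.

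An algorithm of either kind, repeated a constant number of times, would thus distinguish (A) from (B) in polynomial time. This contradicts Theorem 2. ∎
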